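\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\bQ{\bar{\Q}}
\def\D{\Delta}
\def\G{\Gamma}
\def\e{\epsilon}
\def\la{\lambda}
\def\ra{\rightarrow}
\def\cF{{\cal F}}
\def\cO{{\cal O}}
\def\Spec{\mathrm{Spec}}
\def\Gal{\mathrm{Gal}}
\def\Tr{\mathrm{Tr}}
\def\rk{\mathrm{rk}\,}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\title{Number fields with prescribed completions and bounded root discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We construct number fields of any given degree $n$ that have prescribed
completions of bounded local degree at finitely many places and discriminant
at most $C^n$. It follows that totally real fields of bounded root
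discriminant exist in every degree, and that the critical determinant for
the product of $n$ real linear forms grows only exponentially.
\end{abstract}

Let $S$ be a finite set of places of $\Q$ and $n$ a positive integer. For
each $v\in S$, let $E_v$ be an \'etale algebra of degree $n$ over $\Q_v$, that
is, a product of field extensions whose degrees add up to $n$. We call these
degrees the {\em local degrees}. There is always a number field $K$ with
$$K\otimes \Q_v\simeq E_v \qquad (v\in S).$$
To find one, approximate a defining polynomial of each $E_v$, together with an
Eisenstein polynomial at one further prime, and apply Krasner's lemma. Denote
by $d_K$ the discriminant of $K$. The estimate that this procedure gives for
the {\em root discriminant} $|d_K|^{1/n}$ grows with $n$. We will show that
the growth can be avoided.

\begin{thm}
For every $S$ and every $b\geq 1$ there is a constant $C=C(S,b)$ with the
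following property. For any $n\geq 1$ and any \'etale algebras $E_v$,
$v\in S$, of degree $n$ with local degrees at most $b$, there is a number
field $K$ of degree $n$ such that
$$K\otimes\Q_v\simeq E_v \quad (v\in S) \qquad \mbox{and}\qquad |d_K|\leq C^n.$$
\end{thm}

\begin{cor}
There is an absolute constant $C$ such that every signature $(r_1,r_2)$ is
the signature of a number field of root discriminant at most $C$. In
particular, there are totally real fields of every degree with bounded root
discriminant. These can be taken to split completely at any given finite set
of primes, the bound then depending on the set.
\end{cor}

By Minkowski's inequality, the theorem is best possible apart from the value
of $C$. The classical source of fields with bounded root discriminant is the
class field towers of Golod and Shafarevich \cite{GS}. Martinet \cite{Ma}
found a totally real tower of root discriminant less than $1059$, and Hajir,
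Maire and Ramakrishna \cite{HMR} found towers with infinitely many split
primes. The degrees in a $p$-tower, however, are powers of $p$ up to a bounded
factor, and the places above a given place of the base all behave alike. The
difficulty presented by the remaining degrees, the prime ones for example, is
pointed out in Odlyzko's survey \cite{Od}. For totally real fields of
arbitrary degree $n$, the bound in current use is linear in $n$
(see \cite{PD}, lemma 8.6, where it is $64n$).

The totally real case is the one that matters in the geometry of numbers. A
lattice in $\R^n$ is {\em admissible} if $|x_1\cdots x_n|\geq 1$ for all of
its non-zero vectors, and the {\em critical determinant} $\delta_n$ is the
infimum of the covolumes of such lattices. They are used in the theory of
uniform distribution and numerical integration \cite{Sk}. A direct sum of
admissible lattices is not admissible, so each dimension requires its own
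construction. We obtain:
\begin{cor}
There is an absolute constant $C$ such that
$$n^n/n!\leq \delta_n\leq C^n$$
for every $n$.
\end{cor}

The lower bound here is Minkowski's. Our fields are cut out by functions on a
tower of curves over $\Q$ in which a rational point splits completely. Such
towers, unramified even over an integral model, were recently constructed by
Chenal \cite{Ch} and by Keller and Pagano \cite{KP}, and lemma 1.1 is a
version of their construction suited to our purpose. We place a bounded
number of zeros, with prescribed local behavior, near each point of the split
fiber. To do so, we need to divide the fiber into subsets of exactly
prescribed sizes by means of integral functions that are bounded at {\em all}
of its points at once. This is the main step. It combines Bost's lower bound
for the Faltings height with a theorem of Frankl and R\"odl \cite{FR} on
families of finite sets. The set of zeros is then shown to be irreducible by
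making one place dominate the others, an idea that goes back to Sprind\v{z}uk
\cite{Sp} and Bombieri \cite{Bo}.

\section{Proof of theorem}

Put $u=1/t$. Let $\D\in \Z[t]$ be a product of an even number of distinct
factors $t-a$ with $a\in\Z$. By a {\em cover of type $\D$} we mean a finite
Galois extension $L$ of $\Q(t)$ such that:

(a) $L$ lies in the fraction field of $\Z[[u]]$;

(b) $L$ contains $\sqrt{\D}$, has ramification index 2 above the zeros of
$\D$, and is unramified elsewhere.

\begin{lem}
If $r$ is a sufficiently large power of 2 and
$$\D=\prod_{i=1}^r(t-i)(t-i-8r),$$
then there is a cover of type $\D$ and degree $2^m$ for every $m\geq r$.
\end{lem}
{\em Proof.} Let $\Pi$ be the Galois group of the maximal pro-2 extension of
$\bQ(t)$ in $\bQ((u))$ that is unramified away from the zeros of $\D$. This is
a pro-2 geometric fundamental group with base-point $\infty$, and it has
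$2r-1$ generators $x_i$. The group $\Gal(\bQ/\Q)$ acts on the coefficients of
Laurent series, and hence on $\Pi$ by conjugation. The branch points are
rational, so the action on the Frattini quotient of $\Pi$ is trivial, and the
image of $\Gal(\bQ/\Q)$ in the automorphism group of $\Pi$ is pro-2. By the
specialization theorem (\cite{SGA1}, expos\'e XIII), the action is unramified
at the primes $p>9r$. A quadratic field unramified at these primes lies in the
field generated by $\sqrt{-1}$ and the $\sqrt{p}$ with $p\leq 9r$. The image
is therefore topologically generated by $\pi(9r)+1$ elements $\sigma_j$, where
$\pi$ counts primes.

Let $\Phi$ be the free pro-2 product of $r$ groups $\langle g_i\rangle$ of
order 2. We construct a surjection $\Pi\ra\Phi$ by Harbater's patching method
(see \cite{Liu}), after fixing an embedding $\bQ\subset\bQ_2$. Cover the rigid
projective line over $\Q_2$ by the disjoint discs
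$$U_i=\{|t-i|_2\leq |r|_2\}, \qquad 1\leq i\leq r,$$
and the affinoid $U_0=\{|t-i|_2\geq |r|_2 \mbox{ for all } i\}$. The double
cover
$$y^2=1-8r/(t-i)$$
of $U_i$ is branched at $i$ and $i+8r$, and the binomial series splits it over
$U_0\cap U_i$. Let $G$ be a finite quotient of $\Phi$ in which each $g_i$ is
non-trivial. Induce the double cover from $\langle g_i\rangle$ to $G$, and
glue it to $G\times U_0$ by means of the splitting. The resulting cover is
algebraic by rigid GAGA, and geometrically connected because the $g_i$
generate $G$. It has the base-point $(1,\infty)$ and is compatible with change
of $G$. In the limit we get the required surjection. All of these covers have
ramification index 2 at the zeros of $\D$ and split over the disc $|u|_2<1$,
which lies in $U_0$.

Let $\G$ be the quotient of $\Phi$ by the closed normal subgroup generated by
the images of the $\sigma_j(x_i)x_i^{-1}$. These elements lie in the Frattini
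subgroup, so $\G$ has a minimal set of $r$ generators, subject to at most
$$r+(2r-1)(\pi(9r)+1)$$
relations. For large $r$ this is less than $r^2/4$, and then $\G$ is infinite
by the Golod--Shafarevich inequality (\cite{NSW}, theorem 3.9.7). For each
$m\geq r$, choose an open normal subgroup of index $2^m$ contained in the
Frattini subgroup of $\G$, and let $\bar{L}\subset \bQ((u))$ be the
corresponding field. The map $\Pi\ra \G$ is invariant under $\Gal(\bQ/\Q)$.
Hence this group preserves $\bar{L}$ and commutes with $\Gal(\bar{L}/\bQ(t))$.
Its fixed field $L\subset\Q((u))$ is thus Galois of degree $2^m$ over $\Q(t)$.
It contains the square roots of the $(t-i-8r)/(t-i)$, and (b) follows.

For (a), it suffices to show that an element of $L$ integral over $\Z[u]$ lies
in $\Z_p[[u]]$ for every $p$. For $p=2$, the splitting shows that its series
converges on $|u|_2<1$. It is bounded there by 1, so its coefficients are
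integral. For odd $p$, we are asking for a form of the constancy of
prime-to-$p$ covers on residue discs (\cite{KT}, theorem 0.1), which for
2-groups can be checked directly. Since $\Z_p[[u]]$ is a unique factorization
domain, we need only show that $L$ lies in its fraction field ${\cal K}$. We
reach $L$ from $\Q(t)$ by quadratic steps, so suppose that $f\in L\cap{\cal K}$
is non-zero and $\sqrt{f}\in L$. As $u^{2r}\D$ is a unit of $\Z_p[[u]]$, the
extension ${\cal K}(\sqrt{f})$ is unramified at every height one prime other
than $(p)$. Up to a square, $f$ is therefore a power of $p$ times a unit, that
is, a constant times an element of $1+u\Z_p[[u]]$. The second factor is a
square by Hensel's lemma, and so is the first, because $f$ is a square in
$\Q_p((u))$. $\Box$
\medskip

Given a cover $L$ of degree $D$, let $Y$ be its smooth projective curve and
$F\subset Y$ the fiber over $t=\infty$. By (a), $Y$ is geometrically connected
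and $F$ consists of $D$ rational points. The expansions
$$f_P=\sum_j c_{P,j}(f)\,t^j\in\Q((u)), \qquad P\in F,$$
of an element $f\in L$ are its Galois conjugates. Denote by $A$ the integral
closure of $\Z[t]$ in $L$, and by $A_k$ the subgroup of elements whose poles
have order at most $k$.

\begin{lem}
A function $f\in L$ with no poles outside $F$ lies in $A$ if and only if all
the $c_{P,j}(f)$ are integers. The $\Z[t]$-module $A$ is finite and locally
free, and its dual $A^{\vee}$ for the trace form satisfies
$\D A^{\vee}\subset A$. In particular, $A[1/\D]$ is \'etale over $\Z[t]$.
\end{lem}
{\em Proof.} If $f\in A$, then $u^kf$ is integral over $\Z[u]$ for large $k$,
and its conjugates lie in $\Z[[u]]$ by (a). Conversely, if the $c_{P,j}(f)$
are integers, the characteristic polynomial of $f$ has coefficients in
$\Q[t]\cap\Z((u))=\Z[t]$.

The module $A$ is finite and reflexive over a regular ring of dimension two,
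hence locally free, and the inclusion can be checked at the height one primes.
At those of residue characteristic zero, it follows from (b). Above $(p)$, the
prime $p$ of $\Z[[u]]$ induces a valuation of $L$ with uniformizer $p$. Its
residue field lies in $\F_p((u))$, which is separable over $\F_p(u)$. This
valuation is thus unramified, and so are its conjugates. $\Box$
\medskip

For a place $v$ of $\Q$, consider the disc $|t|_v>1$ if $v$ is finite, or the
disc $|t|>\max_{\D(a)=0}|a|$ if $v=\infty$. The series $f_P$, $f\in A$, converge
there away from $t=\infty$, and they define a section of $Y$ over the disc,
rational over $\Q_v$. We call it the {\em sheet} of $P$. Since $Y$ is \'etale
over the disc, the $D$ sheets are disjoint and exhaust its inverse image. For
$f\in A_k$ and $y\in (Y\setminus F)(\bQ_p)$, we have
\be\label{padic}
|f(y)|_p\leq \max(1,|t(y)|_p)^k,
\ee
by integrality if $|t(y)|_p\leq 1$, and by the expansion on a sheet otherwise.

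Discriminants will be estimated by the following variant of the classical
formula for the different in terms of a derivative.

\begin{lem}
Let $s\in A$, and let $z\in Y\setminus F$ be a closed point with residue field
$K$ such that $s(z)=0$ and $t(z)$ is an algebraic integer. Then the value of
$\D\, ds/dt$ at $z$ lies in the different of $K$.
\end{lem}
{\em Proof.} Put $B=A\otimes_{\Z}A$, write $[a]=a\otimes1-1\otimes a$, and let
$\mu$ stand for the multiplication maps. We have
$B/([t])=A\otimes_{\Z[t]}A$, and $[t]$ is not a zero-divisor, because $B$ is
flat over $\Z[t]\otimes\Z[t]$. The idempotent of $L\otimes_{\Q(t)}L$ supported
on the diagonal is $\sum b_i\otimes b_i^*$ for any pair of dual bases. By
lemma 1.2, its product with $\D$ lies in $A\otimes_{\Z[t]}A$. Lift this
product to $W\in B$. For each $a\in A$ there is then a unique
$\partial a\in B$ with
$$W[a]=[t]\,\partial a.$$
It follows that $[a]\,\partial s=[s]\,\partial a$. Also, differentiating
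$W[s]=[t]\,\partial s$ in the first factor and applying $\mu$ gives
$\mu(\partial s)=\D\,ds/dt$.

Evaluation at $z$ maps $A$ onto an order of $K$. Let
$w\in\cO_K\otimes\cO_K$ be the image of $\partial s$. Since $s(z)=0$, we have
$[a]w=0$ for all $a\in K$. Therefore,
$$w=\sum_i\omega_i\otimes\mu(w)\,\omega_i^*,$$
where $(\omega_i)$ is a basis of $\cO_K$ and $(\omega_i^*)$ is the dual basis.
So $\mu(w)$ multiplies the inverse different into $\cO_K$. $\Box$
\medskip

From now on, $r$ and $\D$ are fixed as in lemma 1.1, and $L$ is one of the
covers constructed there. No constant below depends on its degree $D$. The
divisor of $dt/\sqrt{\D}$ is $(r-2)F$, so the Riemann--Roch theorem gives
$$\rk A_r=(r/2+1)D, \qquad \rk A_{r-1}=(r/2)D.$$
Put $\rho=22r$ and
$$\|f\|=\max_{P\in F}\ \max_{t\in\C,\ |t|=\rho}|f_P(t)|.$$
For $f\in A_k$, Cauchy's inequality and the maximum principle give
\be\label{arch}
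|c_{P,j}(f)|\,\rho^j\leq\|f\|, \qquad
|f_P(t)|\leq \|f\|\,(|t|/\rho)^k \quad\mbox{for } |t|\geq\rho.
\ee
A non-zero $f\in A$ has $c_{P,j}(f)\neq0$ for some $P$ and some $j\geq0$, and
hence $\|f\|\geq1$. By packing balls of radius $1/2$, we see that a coset of a
subgroup of $A$ of rank $m$ contains at most $(5R)^m$ elements of norm
$\leq R$, for any $R\geq 1$. We need an estimate in the other direction.

\begin{lem}
There is a constant $C$ such that, for all $R\geq2$,
$$\#\{f\in A_r:\|f\|\leq R\}\geq C^{-D}R^{(r/2+1)D}.$$
\end{lem}
{\em Proof.} Put $\theta=t(t+4)(t+8)(t+12)$. Since
$\sqrt{1+4u}\in\Z[[u]]$, the field $L'=L(\sqrt\theta)$ is a cover of type
$\D\theta$ and degree $2D$. We mark the objects attached to it by primes and
define their norms in the same way. The curve $Y'$ has genus $g=rD+1$, and
$$f\mapsto\omega_f=f\,dt/\sqrt{\D\theta}$$
identifies $V=A'_r\otimes\R$ with its space of real holomorphic differentials.
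Give $V$ the Euclidean norm
$$|f|_2^2=i\int_{Y'(\C)}\omega_f\wedge\bar{\omega}_f.$$

We first bound the covolume of $A'_r$. Let $J$ be the Jacobian of $Y'$, and
let $\omega_1,\ldots,\omega_g$ be a basis of the invariant differentials on
its N\'eron model over $\Z$. The scheme $\Spec(A'[1/\D\theta])$ is smooth over
$\Z$ by lemma 1.2, so it maps to the N\'eron model. Each $\omega_j$ therefore
pulls back to an $\omega_f$ with $f\in A'[1/\D\theta]$. Such an $f$ has
integral expansions, and so lies in $A'_r$. By the Riemann bilinear relations,
the square of the covolume of the lattice that these functions span is
$$\int_{J(\C)}|\alpha\wedge\bar\alpha|, \qquad
\alpha=\omega_1\wedge\cdots\wedge\omega_g.$$
(The Hermitian Gram matrix is real, as the forms are defined over $\R$.) Up to
a term $O(g)$, the Faltings height of $J$ over $\Q$ is $-1/2$ times the
logarithm of this integral, and it is at least the stable Faltings height.
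Bost's theorem says that the stable height of any abelian variety of dimension
$g$ is at least $-C_0g$, with $C_0$ absolute (\cite{GR}, appendix). Hence the
covolume of $A'_r$ is at most $C_1^g$.

We next bound the volume of a ball for $\|\cdot\|$, following Gluskin
\cite{Gl}. Parseval's formula on the annulus $10r\leq|t|\leq11r$ of the sheet
of $P$ gives
$$|c_{P,j}(f)|\,\rho^j\leq C_2\,2^j\,|f|_2 \qquad (f\in V,\ j\leq r).$$
Consider the symmetric slabs
$$|c_{P,j}(f)|\,\rho^j\leq C_2\,2^{(r+j)/2} \qquad (P\in F',\ j\leq r).$$
The standard Gaussian measure of such a slab in $V$ is at least that of the
interval $|x|\leq 2^{(r-j)/2}$ in $\R$. The product of these lower bounds over
$j\leq r$ is an absolute constant $p_0>0$. \v{S}id\'ak's inequality \cite{Si}
states that the Gaussian measure of an intersection of symmetric slabs is at
least the product of their measures. So our intersection has Gaussian measure,
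and a fortiori volume, at least $p_0^{2D}$. Summing over $j$, we see that
$\|f\|\leq C_3$ on it.

A symmetric convex body of volume $\nu$ in $V$ contains at least
$2^{-g}\nu/\mbox{covolume}$ lattice points. Thus $A'_r$ has at least
$(R/C_4)^g$ elements of norm $\leq R/2$. The trace from $L'$ to $L$ sends them
to elements of $A_r$ of norm $\leq R$. Its kernel has rank $g-\rk A_r$, so at
most $(5R)^{g-\rk A_r}$ of them have the same image. The lemma follows, since
$g=rD+1$. $\Box$
\medskip

The {\em support} of $f\in A_r$ will mean the set of $P\in F$ with
$c_{P,r}(f)\neq0$.

\begin{cor}
(1) There is a constant $R_0$ such that, for every $X\subset F$ with
$|X|\leq D/2$, some non-zero $f\in A_r$ with $\|f\|\leq R_0$ vanishes on $X$.

(2) For every $\e>0$ there is a constant $R_\e$ such that, for every
$X\subset F$, some $f\in A_r$ with $\|f\|\leq R_\e$ has support contained in
$X$ and missing at most $\e D$ points of $X$.
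\end{cor}
{\em Proof.} Consider the $f\in A_r$ with $\|f\|\leq R$. By (\ref{arch}), the
integers $c_{P,j}(f)$ with $P\in X$ and $0\leq j\leq r$ can be chosen in at
most $(3R)^{(r+1)|X|}$ ways. If $|X|\leq D/2$ and $R$ is a large constant,
this is less than the bound of lemma 1.4. A difference of two functions with
the same coefficients proves (1).

The fibers of $f\mapsto(c_{P,r}(f))_{P\in F}$ are cosets of $A_{r-1}$. So our
functions give at least $(R/C)^D$ distinct vectors in $[-R,R]^F$, for a new
constant $C$. At least $(3C)^{-D}(3R)^{|X|}$ of these vectors agree with one
another outside $X$. Fix one of them. Those that agree with it also at more
than $\e D$ points of $X$ number at most $2^D(3R)^{|X|-\e D}$. If
$(3R)^\e>6C$, they are not all of them, and a difference proves (2). $\Box$
\medskip

The error $\e D$ in (2) is too large for our purpose, since we want to
prescribe the degree and the number of real places exactly. We remove it using
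the theorem of Frankl and R\"odl (\cite{FR}, theorem 1.1), of which we need
the following case: there is an $\e_1>0$ such that, for all large $l$, any
family of more than $(2-\e_1)^{4l}$ subsets of a set with $4l$ elements has
two members whose intersection has exactly $l$ elements.

\begin{lem}
There is an absolute constant $\e_0>0$ with the following property. Let $\cF$
be a family of subsets of a finite set $U$. Suppose that every $X\subset U$
contains a member $X^\circ$ of $\cF$ with $|X\setminus X^\circ|\leq\e_0|U|$.
Then every integer $l$ with $0\leq l\leq|U|/4$ is the cardinality of an
intersection of four members of $\cF$, not necessarily distinct.
\end{lem}
{\em Proof.} The empty set belongs to $\cF$, so we assume $l\geq1$. For
$I\subset U$, let $\delta(I)$ be the least number of elements that must be
removed from $I$ to leave an intersection of two members of $\cF$. We claim
that the average of $\delta(I)$ over the subsets of a given size $m\geq1$ is
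at most $4\e_0m$.

Choose uniformly at random a partition $U=I\sqcup W_1\sqcup W_2$ into parts of
fixed sizes, with $|I|=m$ and with $|W_1|$ and $|W_2|$ differing by at most
one. The sets $X_j=I\cup W_j$ have at least $|U|/2$ elements. Conditionally on
$X_j$, the set $I$ is a uniformly chosen subset of it of size $m$. Hence the
expectation of $|I\setminus X_j^\circ|$ is at most $2\e_0m$. Since
$$X_1^\circ\cap X_2^\circ\subset X_1\cap X_2=I,$$
the claim follows.

If $4\e_0l<1$, some $I$ of size $l$ has $\delta(I)=0$, and we are done.
Otherwise, averaging the claim provides a set $B\subset U$ of size
$4l\geq1/\e_0$ such that the mean of $\delta(I)$ over all $I\subset B$ is at
most $2\e_0|B|$. At least half of these $I$ have $\delta(I)\leq4\e_0|B|$. Let
$H_2$ be the binary entropy function. A given subset of $B$ can be obtained by
removing at most $4\e_0|B|$ elements from no more than $2^{H_2(4\e_0)|B|}$
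sets $I$. So at least
$$2^{(1-\e_0-H_2(4\e_0))|B|}$$
subsets of $B$ are intersections of two members of $\cF$. If $\e_0$ is small
enough, two of them meet in exactly $l$ elements by the theorem of Frankl and
R\"odl. $\Box$

\begin{cor}
Given positive integers $q$ and $\nu$, there are positive integers $c$, $N$
and $R$ with the following property. Whenever $D\geq4q$ and
$D=n_1+\cdots+n_q$ with integers $n_i\geq0$, there are a partition
$F=F_1\sqcup\cdots\sqcup F_q$ with $|F_i|=n_i$ and functions $e_i\in L$ such
that:

(1) $Nt^ce_i\in A_c$ and $\|Nt^ce_i\|\leq R$;

(2) $e_i$ takes the value 1 on $F_i$ and vanishes to order at least $\nu$ on
the rest of $F$.
\end{cor}
{\em Proof.} Put $\e=\e_0/q$, and let $\cF$ consist of the supports of the
$f\in A_r$ with $\|f\|\leq R_\e$. We can assume that $n_q\geq D/q$. Write each
of $n_1,\ldots,n_{q-1}$ as a sum of at most $8q$ non-negative integers not
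exceeding $D/4q$. We remove from $F$, one after another, subsets having these
integers as their sizes. At each step the remaining set $U$ has at least $D/q$
elements. By corollary 1.5(2) and lemma 1.6, the next subset can thus be
chosen inside $U$ as an intersection of four members of $\cF$. The appropriate
unions are $F_1,\ldots,F_{q-1}$, and what is left is $F_q$.

If $\|f\|\leq R_\e$, the values of $f/t^r$ on $F$ are integers of absolute
value at most $R_\e$. Hence
$$1-\prod_{1\leq j\leq R_\e}\Big(1-\frac{f^2}{j^2t^{2r}}\Big)$$
restricts on $F$ to the characteristic function of the support of $f$. Taking
products and sums, and subtracting from 1 in the case of $F_q$, we get
functions restricting to the characteristic functions of the $F_i$. Let the
$e_i$ be their $\nu$-th powers. Each $e_i$ is the value, at functions $f/t^r$
with $\|f\|\leq R_\e$, of a rational polynomial from a finite list depending
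only on $q$ and $\nu$. This implies (1). $\Box$
\medskip

We turn now to the algebras $E_v$. Constants may henceforth depend on $S$ and
$b$, but not on $n$ or the $E_v$. We can assume that $\infty\in S$. There are
only finitely many possibilities for the $E_v$ in each degree, so by the
remark in the introduction we can also assume that $n$ is large. Fix a prime
$\ell\notin S$. Let $m$ be the number of pairs consisting of a place $v\in S$
and an isomorphism class of field extensions $E/\Q_v$ of degree at most $b$.
Put
$$\beta=b!, \qquad q=2m+3, \qquad \nu=(4r+5)\beta,$$
and let $c$ be as in corollary 1.7. Choose the power $D$ of 2 for which
$$c+m\leq n/\beta D<2(c+m).$$
As $n$ is large, $D\geq\max(2^r,4q)$. Write
$$n=\beta(\kappa D+a)+a', \qquad 0\leq a<D,\quad 0\leq a'<\beta,$$
so that $c+m\leq\kappa<2(c+m)$.

We cut each $E_v$ into $D$ pieces. Call an algebra of the form
$E^{\beta/[E:\Q_v]}$, with $E$ a field of degree at most $b$, a {\em block}.
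Then $E_v$ is a product of blocks and a remainder, whose degree is less than
$m\beta$ and congruent to $a'$ modulo $\beta$. List the remainder first and
then the blocks, keeping isomorphic blocks together. Divide the list into
consecutive pieces: one of degree $\beta\kappa+a'$, then $a$ of degree
$\beta(\kappa+1)$, and then $D-a-1$ of degree $\beta\kappa$. Each piece
contains at least $c$ blocks.

Consider the tuple, indexed by $v\in S$, of the isomorphism classes of the
$j$-th pieces. As $j$ increases, it can change after the first piece, after
the $(a+1)$-st, and at most twice for each passage from one kind of block to
another. So it takes at most $q$ values. Call them $(E_{v,i})_{v\in S}$, with
degrees $k_i$ and multiplicities $n_i$. We have
\be\label{types}
E_v\simeq\prod_iE_{v,i}^{\,n_i}, \qquad \sum_in_i=D, \qquad k_i>c, \qquad
|k_i-k_{i'}|\leq\beta.
\ee
The $k_i$ are bounded, so that the list of the $E_{v,i}$ belongs to a finite
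set independent of $n$.

\begin{lem}
There are polynomials $Q_i\in\Q[x]$ of degree $k_i$ with constant term 1, all
congruent modulo $x^{c+1}$, such that:

(1) $\Q_v[x]/(Q_i)\simeq E_{v,i}$ for $v\in S$;

(2) $Q_i$ is irreducible over $\Q_\ell$, and its roots satisfy $|x|_\ell>1$.
\end{lem}
{\em Proof.} The tuples of polynomials of degrees at most $k_i$ that have
constant term 1 and satisfy the congruence form an affine space over $\Q$. The
other conditions are open by Krasner's lemma. By weak approximation, we can
therefore work over one completion at a time. At $\ell$, take
$1-\ell x^{k_i}$.

For $v\in S$, consider the maps
$$\psi_i:E_{v,i}\ra\Q_v^c, \qquad
\alpha\mapsto(\Tr\,\alpha,\ldots,\Tr\,\alpha^c).$$
Let $\alpha_i^0$ be the element that equals $1,2,\ldots,c$ on $c$ of the
blocks and is zero elsewhere. The point $\psi_i(\alpha_i^0)$ does not depend
on $i$. Varying the $c$ scalars gives a Vandermonde matrix, so $\psi_i$ is a
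submersion on an open neighborhood of $\alpha_i^0$. The invertible generators
of $E_{v,i}$ form a dense open subset of this neighborhood. Their image is
then dense and open in a neighborhood of $\psi_i(\alpha_i^0)$. Hence we can
choose invertible generators $\alpha_i$ for which $\psi_i(\alpha_i)$ is
independent of $i$. By Newton's identities, the polynomials
$N_{E_{v,i}/\Q_v}(1-\alpha_ix)$ agree modulo $x^{c+1}$. $\Box$
\medskip

Fix one choice of the $Q_i$ for each of the finitely many lists, and let $Q_*$
be their common truncation in degree $\leq c$. Take the $F_i$ and $e_i$ given
by corollary 1.7 for the multiplicities $n_i$. For $\la\in\Q^\times$, put
$$x=t/\la, \qquad s=Q_*(x)+\sum_ie_i\,\big(Q_i(x)-Q_*(x)\big).$$
Since $x^c$ divides $Q_i-Q_*$, the function $s$ has no poles outside $F$.
After enlarging the constant $N$, we can write its expansion at $P\in F_i$ as
\be\label{exp}
Ns_P=\sum_{j=0}^{k_i+\beta}g_{P,j}(u)\,x^j.
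\ee
Here the $g_{P,j}\in\Z[[u]]$ do not depend on $\la$, they are bounded by a
constant on the complex disc $|u|\leq1/\rho$, and
$$\sum_jg_{P,j}(0)\,x^j=NQ_i(x), \qquad
g_{P,j}\in u^\nu\Z[[u]] \quad\mbox{for } j>k_i.$$
As $\nu>\beta$, the pole of $s$ at $P$ has order exactly $k_i$. The scheme $Z$
of zeros of $s$ therefore has degree $\sum n_ik_i=n$.

Let $v\in S\cup\{\ell\}$. The roots of $Q_i$ in $\bQ_v$ are simple and
non-zero. Surround them by small disjoint closed discs of a common radius. By
(\ref{exp}), on these discs
$$s_P(\la x)=Q_i(x)+O(1/|\la|_v) \qquad (P\in F_i),$$
with a uniform implied constant. So there is a constant $\Lambda$ such that,
if $|\la|_v\geq\Lambda$, the function $s_P(\la x)$ has exactly one zero in
each disc. This is Rouch\'e's theorem or Hensel's lemma, according to the
place. By uniqueness, the correspondence between roots and zeros commutes with
$\Gal(\bQ_v/\Q_v)$. We have found $k_i$ zeros on each sheet belonging to
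$F_i$, and hence all $n$ zeros of $s$. Thus $Z$ is reduced, and (\ref{types})
gives
\be\label{local}
Z\otimes\Q_v\simeq\Spec(E_v) \qquad (v\in S).
\ee
Likewise, $Z\otimes\Q_\ell$ has exactly one closed point on each sheet, and
$|t|_\ell\geq|\la|_\ell$ there. We take $\Lambda$ so large that also
$|t|\geq\rho+1$ on $Z(\C)$. In particular, $\D$ does not vanish on $Z$.

We need a bound for $t$ at the other primes as well. Let $\gamma\in\Z$ be the
product of the leading coefficients of the $NQ_i$, and put
$$\eta=\frac{\beta}{\nu-\beta}=\frac{1}{4(r+1)}.$$
Then for every prime $p$,
\be\label{tbound}
|t|_p\leq|\gamma|_p^{-1}\max(1,|\la|_p,|\la|_p^{-\eta})
\qquad\mbox{on } Z(\bQ_p).
\ee
For a point violating this inequality lies on the sheet of some $P\in F_i$,
and each of $|u|_p$, $|x|_p^{-1}$ and $|u^\nu x^\beta|_p$ is smaller than
$|\gamma|_p$ at that point. The term $j=k_i$ of (\ref{exp}) is then strictly
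larger than all the others, so $s$ does not vanish.

Now fix $\la_0\in\Q$ with $|\la_0|_v\geq\Lambda$ for $v\in S$ and
$|\la_0|_\ell=1$. Let $P_S$ be the product of the primes in $S$, and put
$$\la=\la_0(1+P_S\,\ell^{-h}), \qquad H=h\log\ell,$$
for a large integer $h$. Then $|\la|_\ell=e^H$, and $|\la|_v\geq\Lambda$ for
all $v\in S\cup\{\ell\}$.

\begin{lem}
If $h$ exceeds a suitable constant, then $Z$ is irreducible.
\end{lem}
{\em Proof.} The implied constants in this proof are independent of $h$ as
well. Since $|\la|_\infty=O(1)$, we have $|t|=O(1)$ on $Z(\C)$. The part of
the denominator of $\la$ prime to $\ell$ is bounded, and the numerator is
$O(e^H)$. So (\ref{tbound}) gives
\be\label{sum}
\sum_{p\neq\ell}\ \max_{Z(\bQ_p)}\ \log\max(1,|t|_p)\leq\eta H+O(1).
\ee

Suppose that $Z$ is reducible. Then it has a closed point $z$ whose
$\ell$-adic conjugates lie on the sheets of a non-empty set $X\subset F$ with
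$|X|\leq D/2$. Choose $f$ vanishing on $X$ as in corollary 1.5(1), and let
$T\geq1$ be its least order of vanishing at a point of $X$. For
$0\leq j\leq T/4r$, put
$$f_j=\frac{\D^j}{j!}\,\frac{d^jf}{dt^j}.$$
Above a zero $a$ of $\D$, the function $f$ is a power series in
$(t-a)^{1/2}$. Hence $f_j$ has no poles outside $F$. Its expansions are
integral, and $\deg\D^j\leq T/2$. By lemma 1.2,
$$f_j\in A_{(r+1)T}, \qquad
(f_j)_P\in u^{\lceil T/2\rceil}\Z[[u]] \quad (P\in X).$$

We estimate the conjugates of $f_j(z)$. At $\ell$, their absolute values are
at most $e^{-TH/2}$. At infinity they are $e^{O(T)}$, by (\ref{arch}) and
Cauchy's inequality on discs of radius 1. At the remaining primes we use
(\ref{padic}) and (\ref{sum}). If $f_j(z)\neq0$, the product formula gives
$$0\leq-TH/2+(r+1)T\,(\eta H+O(1))+O(T)=T\,(-H/4+O(1)).$$
For large $H$, therefore, all these $f_j$ vanish at $z$. That is, $f$ has a
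zero of order greater than $T/4r$ at $z$.

Choose $P\in X$ at which $f$ vanishes to order exactly $T$, and write
$f_P=u^T\phi(u)$ with $\phi\in\Z[[u]]$. By (\ref{arch}), $\phi(0)$ is a
non-zero integer of absolute value at most $R_0\rho^T$. On the other hand,
$\phi$ has a zero $u_0\in\bQ_\ell$ of order greater than $T/4r$ with
$|u_0|_\ell\leq e^{-H}$. Division by $u-u_0$ preserves the $\ell$-adic
integrality of a series that vanishes at $u_0$, so
$|\phi(0)|_\ell\leq e^{-TH/4r}$. Consequently,
$$TH/4r\leq\log R_0+T\log\rho.$$
Since $T\geq1$, this is impossible for large $H$. $\Box$
\medskip

Fix such an $h$. The number $\la$ is now a constant, and $Z=\Spec(K)$ for a
number field $K$ of degree $n$, which has the required completions by
(\ref{local}).

It remains to estimate $d_K$. By (\ref{tbound}), there is a constant integer
$M\geq1$ such that $Mt$ is integral on $Z$. Since
$\Z[[u]]\subset\Z[[u/M]]$, the field $L$ is also a cover with respect to the
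variable $Mt$, of type $M^{2r}\D$. A constant multiple of $s$ lies in $A_k$,
where $k=\max k_i$ is bounded. Moreover, $M^kA_k$ is integral over $\Z[Mt]$,
because the $j$-th elementary symmetric function of the conjugates of an
element of $A_k$ has degree at most $jk$ in $t$. We can therefore apply lemma
1.3 with the variable $Mt$. It yields a constant integer $N'\geq1$ such that
$$\xi=N'\,\D\,\frac{ds}{dt}\,\Big|_Z$$
lies in the different of $K$. This element is not zero, since $Z$ is reduced
and lies away from the branch points. On $Z(\C)$ we have
$\rho+1\leq|t|\leq O(1)$, so (\ref{arch}) and Cauchy's inequality bound every
complex conjugate of $\xi$ by a constant $C$. We conclude that
$$|d_K|\leq|N_{K/\Q}(\xi)|\leq C^n.$$
$\Box$

\section{Proof of corollaries}
{\em Corollary 0.2}

Apply the theorem with $S=\{\infty\}$, $b=2$, and
$E_\infty=\R^{r_1}\times\C^{r_2}$. For the last assertion, let $S$ consist of
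$\infty$ and the given primes, and take $E_v=\Q_v^n$ for all $v\in S$. $\Box$
\medskip

{\em Corollary 0.3}

Let $K$ be a totally real field of degree $n$ given by corollary 0.2. Its real
embeddings identify $\cO_K$ with a lattice in $\R^n$ of covolume
$|d_K|^{1/2}$. The product of the coordinates is the norm, so the lattice is
admissible. This proves the upper bound.

For the lower bound, the inequality of arithmetic and geometric means shows
that an admissible lattice has no non-zero vector in the convex body
$\sum|x_i|<n$. This body has volume $(2n)^n/n!$, and Minkowski's theorem
applies. $\Box$

\section{Comment}
Some hypothesis on the $E_v$ is necessary. If $n=p^a$ and
$E_p=\Q_p(p^{1/n})$, the prime $p$ alone contributes a factor of at least $n$
to the root discriminant. It would be natural to replace our bound on the
local degrees by a bound on the local root discriminants, which would allow a
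given prime to remain inert. We do not prove this. In our construction each
local factor is carried by a single sheet, and the estimate for the different
requires the number of zeros on a sheet to be bounded.

The constants are very large, since the tower begins at degree $2^r$ and we
need $\pi(9r)$ to be smaller than about $r/8$. The theorem therefore
determines the order of growth of the logarithm of the least discriminant in
each signature, but gives no useful information about the best constant. In
particular, it does not decide whether the least root discriminant of a
totally real field of degree $n$ tends to a limit.

\end{document}
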